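\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\kk}{\Bbbk}
\newcommand{\one}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\Ass}{\mathcal Ass}
\newcommand{\Ver}{\operatorname{Ver}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Ind}{\operatorname{Ind}}
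\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\FPdim}{\operatorname{FPdim}}
\newcommand{\TILT}[1]{\overline{\mathcal T\!ilt(#1)}}

\begin{document}

\title[Verbally prime algebras in characteristic $p$]{Verbally prime algebras and the higher Verlinde categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the verbally prime T-ideals over a field of characteristic $p>0$ at the level of their multilinear identities. They correspond to the simple algebras in the higher Verlinde categories, which replace the simple superalgebras of Kemer's classification in characteristic zero.
\end{abstract}

\maketitle

\section{Introduction}

Let $\kk$ be a field of characteristic $p\geq 0$ and $\kk\langle x_1,x_2,\dots\rangle$ be the free associative algebra without unit. A {\em T-ideal} is an ideal of this algebra that is stable under all endomorphisms; equivalently, it is the ideal of polynomial identities of some associative algebra. Its {\em multilinear part} is the set of its multilinear elements. A proper T-ideal $T$ is {\em verbally prime} if $T_1T_2\subseteq T$ implies $T_1\subseteq T$ or $T_2\subseteq T$ for all T-ideals $T_1,T_2$.

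When $p=0$, a T-ideal is generated by its multilinear part, and the verbally prime ones were classified by Kemer \cite{K1}. Apart from zero, they are the identities of the Grassmann envelopes of the simple superalgebras $M(a|b)$ and $Q(n)$. When $p>0$ this list is incomplete. Razmyslov \cite{R} and Kemer \cite{K3} used trace identities to find further examples, and Kemer \cite{K4} determined the multilinear parts of the verbally prime T-ideals containing the identities of $2\times2$ matrices. The problem of describing the multilinear parts in general (see \cite{K3,K4}) has remained open.

Semisimplification shows where new examples come from. Let $A$ be an algebra in a $\kk$-linear symmetric monoidal category. A multilinear polynomial $f$ of degree $m$ defines a morphism $f_A:A^{\otimes m}\to A$, built from the multiplication and the symmetric braiding. Put
\begin{equation}
\Id(A):=\{f\text{ multilinear}\mid f_A=0\}.
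\end{equation}
For instance, one can take $A=V_n\otimes V_n^*$, where $V_n$ is the natural module in the semisimplification $\TILT{GL_n}$ of the category of tilting modules. Brundan, Entova-Aizenbud, Etingof and Ostrik \cite{BEEO} showed that these categories are Deligne products of the ones with $n<p$. The latter have tensor functors to the Verlinde category $\Ver_p$, which is the semisimplification of the category of tilting modules for $SL_2$. Dividing that category by smaller ideals and passing to abelian envelopes produces the {\em higher Verlinde categories} of \cite{BEO,Co},
\[
\Ver_p(K)\subset\Ver_{p^2}(K)\subset\cdots\subset\Ver_{p^\infty}(K):=\bigcup_{n\geq1}\Ver_{p^n}(K).
\]
Here $K$ is any algebraically closed field of characteristic $p$.

In this article, we show that these categories account for all verbally prime T-ideals. From now on $p>0$, and $K,K'$ denote algebraically closed extensions of $\kk$ unless we say otherwise. An algebra in $\Ver_{p^\infty}(K)$ is {\em simple} if it is non-zero and has no non-zero proper two-sided ideal.

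\vspace{2mm}
\noindent
{\bf Main Theorem.} {\em
The multilinear parts of the non-zero verbally prime T-ideals of $\kk\langle x_1,x_2,\dots\rangle$ are exactly the sets $\Id(A)$, where $A$ is a simple algebra in $\Ver_{p^\infty}(K)$ for some $K$. Two simple algebras $A\in\Ver_{p^\infty}(K)$ and $A'\in\Ver_{p^\infty}(K')$ satisfy $\Id(A)=\Id(A')$ if and only if they become isomorphic after extending scalars along $\kk$-embeddings of $K$ and $K'$ into a common algebraically closed field. If $K=K'=\kk$, this happens if and only if $A\cong A'$.
}
\vspace{2mm}

The theorem can also be stated in terms of ordinary rings: $\Id(A)$ is the set of multilinear identities of an analog of the Grassmann envelope (Remark~\ref{envelope}). It does not describe the identities that are not multilinear, which in characteristic $p$ carry additional information.

\vspace{2mm}
\noindent
{\bf Example.}
Let $\kk$ be algebraically closed. Any non-zero $X\in\Ver_{p^\infty}(\kk)$ gives a simple algebra $X\otimes X^*$. Two objects give the same identities only if they differ by an invertible object, so the classification problem contains that of all objects of $\Ver_{p^\infty}(\kk)$. For $p$ odd, $\Ver_p(\kk)$ contains the category of super vector spaces, and we recover Kemer's list. For $n<p$, let $L_n\in\Ver_p(\kk)$ be the image of $V_n$, and let $c_m$ be the codimension of $\Id(L_n\otimes L_n^*)$ in the space of multilinear polynomials in $x_1,\dots,x_m$. Then
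\begin{equation}\label{exponent}
\lim_{m\to\infty}c_m^{1/m}=\left(\frac{\sin(\pi n/p)}{\sin(\pi/p)}\right)^{2}.
\end{equation}
This is irrational for $2\leq n\leq p-2$, whereas in characteristic zero the corresponding limit is always an integer \cite{GZ}. These statements are justified at the end of $\S$\ref{ident}.

\vspace{2mm}
The Main Theorem implies a Nullstellensatz for multilinear identities.

\vspace{2mm}
\noindent
{\bf Corollary.} {\em
Let $T$ be a non-zero T-ideal and $f$ be a multilinear polynomial. The T-ideal generated by $f$ is nilpotent modulo $T$ if and only if $f_A=0$ for every $K$ and every simple algebra $A\in\Ver_{p^\infty}(K)$ satisfying the multilinear identities in $T$.
}

\begin{proof}
Let $f^{[n]}:=fz_1fz_2\cdots z_{n-1}f$, where the $n$ copies of $f$ are written in disjoint sets of variables and the $z_i$ are further variables. The T-ideal generated by $f$ is nilpotent modulo $T$ if and only if some $f^{[n]}$ lies in $T$. If that is so, then $f_A=0$ for all $A$ as in the statement, since $\Id(A)$ comes from a verbally prime T-ideal. If not, choose a T-ideal $T'\supseteq T$ that is maximal subject to containing no $f^{[n]}$. It is verbally prime because $f^{[m]}zf^{[n]}=f^{[m+n]}$. Its multilinear part is $\Id(A)$ for some simple $A$, and $f_A\neq0$.
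\end{proof}

We deduce the Main Theorem from a result about monoidal categories. Call a $\kk$-linear symmetric monoidal category {\em integral} if $\operatorname{id}_\one\neq0$ and the tensor product of two non-zero morphisms is non-zero. Semisimplifications are the basic examples. For an object $X$, let
\[
a_m(X):=\sum_{w\in S_m}\operatorname{sgn}(w)\,w\in\End(X^{\otimes m}).
\]
The {\em rank} $\rk X$ is the least $d\geq 0$ such that $a_{d+1}(X)=0$, or $\infty$ if there is none. A {\em PROP} is a $\kk$-linear strict symmetric monoidal category whose objects are the tensor powers of one object $X$.

\vspace{2mm}
\noindent
{\bf Embedding Theorem.} {\em
A PROP has a faithful symmetric monoidal functor to $\Ver_{p^\infty}(K)$ for some $K$ if and only if it is integral and $\rk X<\infty$. Any two such functors become isomorphic over a common algebraically closed extension. Two such functors with $K=\kk$ are isomorphic.
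}
\vspace{2mm}

The PROP is not assumed to be rigid, and its $\Hom$-spaces need not be finite-dimensional. So the theorem applies to algebraic structures of any kind that satisfy a Capelli identity, and not only to associative algebras.

The proof has three steps. First we adjoin duals, using the device of Razmyslov and Zubrilin \cite{R,Z} that makes traces act on alternating polynomials. Next we form a category of fractions, and show by a Laplace expansion that it is a tensor category. For rigid categories in characteristic zero, such a construction is due to O'Sullivan \cite{OS}. The question of which tensor ideals are kernels of functors to tensor categories is studied in \cite{CEO2}. Finally, we map the resulting tensor category to a finite one, following the strategy of passing to an incompressible category from \cite{CEO1}. We can then use the recent theorem of Coulembier and Flake \cite{CF}, also obtained in \cite{OAI}, that finite symmetric tensor categories fiber over $\Ver_{p^\infty}$. That theorem and its consequences in \cite{CFNO} are essential inputs. The last step amounts to the case that we need of the conjecture of \cite{BEO} for categories which are not finite.

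\vspace{2mm}
\noindent
{\em Conventions.}
All categories are essentially small, apart from categories of presheaves and of ind-objects and their quotients. All functors are $\kk$-linear. A {\em tensor category} over a field $K\supseteq\kk$, not necessarily algebraically closed, is an Abelian rigid symmetric monoidal category with $\End(\one)=K$ whose objects have finite length. A {\em tensor functor} is an exact symmetric monoidal functor between tensor categories, possibly over different fields. Algebras in tensor categories are associative, and unital unless stated otherwise.

\section{Background about tensor categories}

In this section, we collect some elementary facts about ranks and state the results that we quote.

\begin{lemma}\label{ranks}
We have $\rk(X\oplus Y)\leq\rk X+\rk Y$ and $\rk(X\otimes Y)\leq\rk X\cdot\rk Y$. If $X$ has a dual, then $\rk X^*=\rk X$.
\end{lemma}

\begin{proof}
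Let $d=\rk X$ and $e=\rk Y$, which we may assume to be finite. On a summand of $(X\oplus Y)^{\otimes(d+e+1)}$ with $i$ factors $X$ and $j$ factors $Y$, the antisymmetrizer factors through $a_i(X)\otimes a_j(Y)=0$.

For the second claim, recall from \cite[Theorem 4.2]{DP} that the kernel of the action of $\kk S_m$ on $(\kk^d)^{\otimes m}$ is the ideal generated by $a_{d+1}$, or zero if $m\leq d$. Hence, the action of $\kk S_m\otimes\kk S_m$ on $X^{\otimes m}\otimes Y^{\otimes m}$ factors through its action on $(\kk^d)^{\otimes m}\otimes(\kk^e)^{\otimes m}$. There the diagonal antisymmetrizer vanishes for $m>de$. The last claim follows by transposing.
\end{proof}

\begin{lemma}\label{length}
Consider an Abelian symmetric monoidal category in which $\otimes$ is exact and the tensor product of non-zero objects is non-zero. Then the length of any object $X$ is at most $\rk X$, and so is the rank of any subquotient of $X$.
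\end{lemma}

\begin{proof}
Take a chain $0=M_0\subsetneq M_1\subsetneq\cdots\subsetneq M_m\subseteq X$. Restrict $a_m(X)$ to $M_1\otimes\cdots\otimes M_m$, then project to $X/M_0\otimes\cdots\otimes X/M_{m-1}$. Only the identity permutation contributes, so the image is $\bigotimes_iM_i/M_{i-1}\neq0$. Thus $m\leq\rk X$. The statement about subquotients is clear.
\end{proof}

In a tensor category, $\one$ is simple and $\otimes$ is exact. So non-zero morphisms $U\to\one$ are surjective, and the category is integral. A tensor functor $F:\cD\to\cD'$ is faithful and induces an embedding $K\to K'$ of ground fields. The maps
\begin{equation}\label{homs}
K'\otimes_K\Hom_\cD(\one,M)\to\Hom_{\cD'}(\one,FM)
\end{equation}
are injective, as one sees by applying $F$ to the largest subobject of $M$ that is a direct sum of copies of $\one$. The following converse is also known \cite{CEOP}.

\begin{lemma}\label{exact}
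A faithful symmetric monoidal functor $F$ between tensor categories is exact.
\end{lemma}

\begin{proof}
Let $0\to Y'\xrightarrow{f}Y\xrightarrow{g}Y''\to0$ be exact. Pull back $g\otimes1:Y\otimes Y''^*\to Y''\otimes Y''^*$ along the coevaluation. This gives a surjection $u:U\to\one$ and a morphism $s:U\otimes Y''\to Y$ with $gs=u\otimes1$. Then $u\otimes1-s(1\otimes g)=ft$ for some $t:U\otimes Y\to Y'$, and $t(1\otimes f)=u\otimes1$. So $u\otimes1$ is null-homotopic on our complex. Therefore $F(u)\otimes1$ vanishes on the homology of its image under $F$. Since $F(u)$ is surjective, that homology is zero.
\end{proof}

The categories $\Ver_{p^n}(K)$ are finite tensor categories, and they are compatible with extension of $K$. Each object is a subquotient of the image of a tilting module for $SL_2$, so has finite rank. We need the following deeper results.

\begin{theorem}\label{quoted}
Let $K$ be algebraically closed of characteristic $p$.
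\begin{enumerate}
\item Every finite tensor category over $K$ has a $K$-linear tensor functor to $\Ver_{p^n}(K)$ for some $n$ \cite[Theorem B]{CF}.
\item In $\Ver_{p^n}(K)$, each simple object $L\not\cong\one$ has $\Sym^mL=0$ for some $m$. Each non-split embedding $\one\to M$ induces the zero map $\one\to\Sym^mM$ for some $m$ \cite[Theorem A]{CFNO}.
\item Any two $K$-linear tensor functors from a tensor category over $K$ to $\Ver_{p^\infty}(K)$ are isomorphic \cite[$\S$4.1]{CFNO}.
\item For a surjection $M\to\one$ in a finite tensor category over $K$, the induced map $\Sym^mM\to\one$ splits for some $m\geq1$ \cite[$\S$4.2]{CFNO}.
\item An algebra in a finite tensor category over $K$ with no non-zero nilpotent ideal is a product of simple algebras, and its modules form an exact module category \cite{CST}.
\end{enumerate}
\end{theorem}

\section{Construction of the category of fractions}

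We begin by adjoining duals to a PROP. Suppose that $\rk X=d<\infty$. Put $U:=X^{\otimes d}$ and $a:=a_d(X)$, which is non-zero provided that $\operatorname{id}_\one\neq0$. Number the tensor factors of $X\otimes U$ from $0$ to $d$. Since $a_{d+1}(X)=\big(1-\sum_{i}(0\;i)\big)(1\otimes a)$, we have
\begin{equation}\label{yank}
\sum_{i=1}^d(0\;i)\circ(1\otimes a)=1\otimes a.
\end{equation}
For $h:Y\otimes X\to Z\otimes X$, let $h_{(i)}:Y\otimes U\to Z\otimes U$ be the morphism which applies $h$ to $Y$ and the $i$th factor of $U$. If $X$ has a dual, we can compose (\ref{yank}) with $h$ acting on the factor $0$ and take the partial trace over that factor. The result is
\begin{equation}\label{trace}
\sum_{i=1}^dh_{(i)}\circ(1\otimes a)=\Tr(h)\otimes a.
\end{equation}
When $X$ has no dual, we use this formula as a definition.

\begin{proposition}\label{duals}
Let $\cS$ be an integral PROP with $\rk X<\infty$. There is a faithful symmetric monoidal functor from $\cS$ to an integral rigid category $\cA$ whose objects are the words $X^{\otimes i}\otimes(X^*)^{\otimes j}$. Any faithful symmetric monoidal functor from $\cS$ to a tensor category extends to a faithful symmetric monoidal functor on $\cA$.
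\end{proposition}

\begin{proof}
For $Y,Z\in\cS$, let $M(Y,Z)$ be the union of the spaces $\Hom(Y\otimes U^{\otimes n},Z\otimes U^{\otimes n})$ along the maps $h\mapsto h\otimes a$. These maps are injective because $\cS$ is integral. We call the copies of $U$ {\em registers}. Thus an element of $M(Y,Z)$ uses finitely many registers and acts as $a$ on all of the others. The finitary symmetric group acts on $M(Y,Z)$ by permuting the registers. Let $\cS'(Y,Z)$ be the subspace of invariants, which consists of the elements that do not depend on which registers they are placed in. One should think of such an element as a fraction $h/a^{\otimes n}$.

Define the composition and the tensor product of two invariant elements by placing them in disjoint sets of registers. Any two such placements are linked by moves that change the registers of one element at a time. So the result is independent of the placement, hence, it is invariant. This makes $\cS'$ into a symmetric monoidal category containing $\cS$. It is integral since $\cS$ is.

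For $h\in\cS'(Y\otimes X,Z\otimes X)$, choose a register not used by $h$ and set
\[
\Tr(h):=\sum_{i=1}^dh_{(i)}\circ a\in M(Y,Z),
\]
where $i$ runs over the factors of that register and $a$ acts on it. We check that this is independent of the choice. Take a second unused register, with factors $j'$ and antisymmetrizer $a'$. Applying (\ref{yank}) first to the second register and then to the first gives
\[
\sum_ih_{(i)}\,a'a=\sum_{i,j}h_{(i)}\,(i\;j')\,a'a=\sum_j\Big(\sum_i(i\;j')\,a\Big)h_{(j')}\,a'=\sum_ja\,h_{(j')}\,a',
\]
as required. Hence $\Tr(h)\in\cS'(Y,Z)$.

The operation $\Tr$ is natural in $Y$ and $Z$, and it commutes with tensoring by a morphism on the left. By (\ref{yank}), it sends the braiding of $X\otimes X$ to $\operatorname{id}_X$. The traces over two copies of $X$ can be taken in either order, since changing the order only exchanges two registers. Define the trace over $W=X^{\otimes m}$ by iteration. Given $h:Y\otimes W\to Z\otimes W'$ and $g:W'\to W$, we can take the trace of $(1\otimes s_{W',W})(h\otimes g)$ over $W$ and $W'$ in both orders, where $s$ is the braiding. This shows that $\Tr_W((1\otimes g)h)=\Tr_{W'}(h(1\otimes g))$. So $\cS'$ is a traced monoidal category in the sense of \cite{JSV}.

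By \cite[$\S\S$4--5]{JSV}, $\cS'$ is a full monoidal subcategory of a rigid symmetric monoidal category $\cA$ with objects $Y\otimes Y'^*$ for $Y,Y'\in\cS'$ and
\[
\Hom_\cA(Y\otimes Y'^*,Z\otimes Z'^*)=\cS'(Y\otimes Z',Z\otimes Y').
\]
Moreover, trace-preserving symmetric monoidal functors from $\cS'$ to rigid categories extend to $\cA$. The tensor product of morphisms in $\cA$ is that of $\cS'$ up to braidings, so $\cA$ is integral.

Finally, let $F$ be a faithful symmetric monoidal functor from $\cS$ to a tensor category. Let $h\in\cS'(Y,Z)$ use $n$ registers. By duality, view $F(a^{\otimes n})$ as an embedding $\alpha:\one\to W$ and $F(h)$ as a morphism $\one\to FZ\otimes(FY)^*\otimes W$. The invariance of $h$ says that $F(h)\otimes\alpha$ is unchanged when the two copies of $W$ are swapped. Projecting one copy to the cokernel of $\alpha$, we see that $F(h)=\theta\otimes\alpha$ for a unique $\theta:FY\to FZ$. The assignment $h\mapsto\theta$ is a faithful symmetric monoidal functor on $\cS'$. It preserves traces by (\ref{trace}), so it extends to $\cA$, and the extension is again faithful.
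\end{proof}

Now let $\cA$ be any integral rigid symmetric monoidal category whose objects have finite rank. By a {\em denominator} we mean a non-zero morphism $u:U\to\one$, where now $U$ is any object of $\cA$. The tensor product of two denominators is a denominator. The key observation is that every morphism splits up to a denominator.

\begin{lemma}\label{laplace}
For any $f:Y\to Z$ in $\cA$, there are a denominator $u:U\to\one$ and a morphism $g:U\otimes Z\to Y$ such that $u\otimes f=f\circ g\circ(1\otimes f)$.
\end{lemma}

\begin{proof}
Choose $r\geq0$ maximal such that $\Delta:=a_r(Z)\circ f^{\otimes r}\neq0$, and expand the equation $a_{r+1}(Z)\circ f^{\otimes(r+1)}=0$. The permutations fixing $r+1$ contribute $\Delta\otimes f$. For any other permutation, the strand leaving the last input differs from the strand reaching the last output. Slide $f$ to the beginning of the first of these strands and to the end of the second. This shows that $\Delta\otimes f=(1\otimes f)\circ g'\circ(1\otimes f)$ for some $g':Y^{\otimes r}\otimes Z\to Z^{\otimes r}\otimes Y$. Now take $U:=(Z^{\otimes r})^*\otimes Y^{\otimes r}$, and let $u$ and $g$ correspond to $\Delta$ and $g'$ by duality.
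\end{proof}

\begin{proposition}\label{fractions}
There are a tensor category $\Frac(\cA)$ over an extension of $\kk$ and a faithful symmetric monoidal functor $\cA\to\Frac(\cA)$ with the following properties.
\begin{enumerate}
\item Every object is a quotient of a finite direct sum of objects of $\cA$. In particular, it has finite rank.
\item Any faithful symmetric monoidal functor from $\cA$ to a tensor category extends to a tensor functor on $\Frac(\cA)$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma~\ref{ranks}, we may replace $\cA$ by its additive envelope. Let $\cP\supset\cA$ be the Abelian category of $\kk$-linear presheaves on $\cA$, equipped with Day convolution. The objects of $\cA$ are compact projective generators of $\cP$. They are flat since they are rigid, and we use them to define $\Tor$.

Call $M\in\cP$ {\em torsion} if for every $x:Y\to M$ with $Y\in\cA$ there is a denominator $u$ such that $u\otimes x=0$. The torsion objects form a Serre subcategory closed under direct sums. It is stable under tensoring with $Z\in\cA$, because $\Hom(Y,Z\otimes M)=\Hom(Z^*\otimes Y,M)$. Hence, $\Tor_i(N,M)$ is torsion for all $i$ and $N$ if $M$ is torsion. It follows that the Serre quotient $\cQ$ of $\cP$ by the torsion objects inherits a symmetric monoidal structure. The functor $\cA\to\cQ$ is faithful as $\cA$ is integral. A non-zero subobject of $\one$ in $\cP$ contains the image of a denominator, and the cokernel of a denominator is torsion. So $\one$ is simple in $\cQ$.

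Let $M\in\cP$ be the cokernel of a morphism $f:Y\to Z$ in $\cA$, and take $u$ and $g$ as in Lemma~\ref{laplace}. The morphism $u\otimes1-fg:U\otimes Z\to Z$ vanishes on the image of $1\otimes f$, so it induces a morphism $U\otimes M\to Z$. We conclude that
\begin{equation}\label{factors}
u\otimes1_M:U\otimes M\to M\quad\text{factors through the object }Z\in\cA.
\end{equation}
Therefore $u\otimes1$ is zero on $\Tor_1(M,N)$, which is thus torsion for all $N$. Every object of $\cP$ is a filtered colimit of such objects $M$. This proves that $\otimes$ is exact on $\cQ$.

If $M,N\in\cQ$ are non-zero, there is a non-zero morphism $Y\to M$ with $Y\in\cA$. It gives an embedding $\one\to Y^*\otimes M$, hence, an embedding $N\to Y^*\otimes M\otimes N$. So $M\otimes N\neq0$. By Lemma~\ref{length}, the objects of $\cA$ have finite length in $\cQ$.

Let $\Frac(\cA)$ be the subcategory of all objects of $\cQ$ of finite length. Each of them is a quotient of an object of $\cA$, so $\Frac(\cA)$ is closed under $\otimes$. Moreover, each is the cokernel of a morphism $f$ in $\cQ$ between rigid objects. As $\otimes$ is exact, such a cokernel is rigid with dual $\ker f^*$. Finally, $\End(\one)$ is a field because $\one$ is simple. This gives a tensor category satisfying (1).

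For (2), let $F:\cA\to\cE$ be as stated, and extend it to a symmetric monoidal functor $F:\cP\to\Ind\cE$ preserving colimits. For any denominator $u$, the morphism $F(u)$ is surjective. It follows that $F$ kills all torsion objects. For $M$ as in (\ref{factors}), the surjection $F(u)\otimes1:F(U)\otimes L_1F(M)\to L_1F(M)$ factors through $L_1F(Z)=0$, where $L_1F$ is the first left derived functor. So $L_1F$ vanishes on such $M$, hence, on all of $\cP$. Thus $F$ is exact and descends to $\cQ$. It takes $\Frac(\cA)$ into $\cE$ by (1).
\end{proof}

\section{Passage to a finite tensor category}

In this section, we complete the proof of the Embedding Theorem. We only consider tensor categories in which all objects have finite rank, and their ground fields are arbitrary until further notice. A tensor functor is {\em dominant} if every object of its target is a quotient of an object in its image. Let $R$ be a commutative algebra in $\Ind\cD$ and $W\subseteq R$ be a subobject. We write $W^m$ for the image of $W^{\otimes m}$ in $R$, and call $W$ {\em nilpotent} if some $W^m$ is zero.

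\begin{lemma}\label{point}
If $W\subseteq R$ has finite length and is not nilpotent, there are a dominant tensor functor $F:\cD\to\cD'$ and an algebra homomorphism $F(R)\to\one$ that is non-zero on $F(W)$.
\end{lemma}

\begin{proof}
Divide $R$ by an ideal that is maximal subject to containing no $W^m$. Then every non-zero ideal contains a power of $W$, so the product of two non-zero subobjects of $R$ is non-zero. Let $\cA$ be the category of the $R$-modules $M\otimes R$ for $M\in\cD$. It is rigid, and its objects have finite rank. It is integral because $\Hom_\cA(M\otimes R,N\otimes R)=\Hom(N^*\otimes M,R)$, with the tensor product of morphisms given by multiplication in $R$. Put $\cD':=\Frac(\cA)$. The functor $F:\cD\to\cA\to\cD'$ is faithful, so it is a tensor functor by Lemma~\ref{exact}, and it is dominant. Each subobject $M\subseteq R$ of finite length defines a morphism $M\otimes R\to R$ in $\cA$. Together these give the required homomorphism.
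\end{proof}

By a {\em point} of $R$ we mean an algebra homomorphism $R\to K'$ in $\Ind\cD$. Here $K'$ is an extension of the ground field of $\cD$, viewed as a direct sum of copies of $\one$.

\begin{lemma}\label{maximal}
Suppose that $\cD_0$ has an object $X$ such that every object is a quotient of a sum of words $X^{\otimes i}\otimes(X^*)^{\otimes j}$. Then there is a dominant tensor functor $\cD_0\to\cD$, where $\cD$ has algebraically closed ground field and satisfies:
\begin{itemize}
\item[(N)] in any commutative algebra in $\Ind\cD$, a subobject of finite length that is killed by all points is nilpotent.
\end{itemize}
\end{lemma}

\begin{proof}
Enumerate the words as $W_1,W_2,\dots$, using the same notation for their images under tensor functors. In any target, $\dim\Hom(\one,W_i)$ is bounded by the rank of $W_i$ in $\cD_0$, by Lemma~\ref{length}. So we can choose dominant functors $\cD_{i-1}\to\cD_i$ successively in such a way that $\dim\Hom_{\cD_i}(\one,W_i)$ is as large as possible. By (\ref{homs}), further tensor functors do not decrease this dimension. Applying Lemma~\ref{point} to an algebraic closure of the ground field, we can also arrange that the ground field of $\cD_i$ contains an algebraic closure of that of $\cD_{i-1}$.

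Let $\cD$ be the colimit of the categories $\cD_i$. It is Abelian and rigid, and $\End(\one)$ is an algebraically closed field $K$. Any finite chain of subobjects comes from some $\cD_i$, so lengths are bounded by ranks. Thus $\cD$ is a tensor category, and it is dominant over every $\cD_i$.

Let $F:\cD\to\cD'$ be dominant. By construction, (\ref{homs}) is bijective when $M$ is a word. Dualizing a presentation of $M^*$ shows that any $M\in\cD$ is the kernel of a morphism between sums of words. So (\ref{homs}) is always bijective. Dually, $\Hom_{\cD'}(FM,\one)=\Hom_{\Ind\cD}(M,K')$ for all $M\in\cD$, compatibly with composition and tensor product. Hence, algebra homomorphisms $F(R)\to\one$ are the same as points $R\to K'$. Now (N) follows from Lemma~\ref{point}.
\end{proof}

Fix $\cD$ as in Lemma~\ref{maximal}, with ground field $K$. We are going to show that $\cD$ is finite.

\begin{lemma}\label{small}
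Every invertible object of $\cD$ has finite order, and $\dim\Ext^1_\cD(\one,\one)\leq1$.
\end{lemma}

\begin{proof}
If $L$ is invertible, the self-braiding of $L^{\otimes2}$ is trivial. So $L^{\otimes2}$ is not nilpotent in $\Sym(L^{\otimes2})$. By (N), it has a non-zero morphism to $\one$, hence $L^{\otimes2}\cong\one$.

Suppose that $\dim\Ext^1(\one,\one)\geq2$. We claim that there is a non-split extension $0\to\one\to E\to\one\to0$ such that the image $\Lambda$ of $\partial:=1-s_{E,E}$ on $E\otimes E$ has length one. For $p$ odd, any extension has this property, since $\partial/2$ is an idempotent and its image can be computed on the associated graded object.

For $p=2$, we have $\partial^2=0$, and we write $\hat H$ for $\ker\partial/\operatorname{im}\partial$. Choose an extension $0\to\one\to\tilde E\to K^2\to0$ whose pullback along each non-zero $w\in K^2$ is non-split. Let $N$ be the kernel of $\tilde E\otimes\tilde E\to K^2\otimes K^2$. The braiding swaps the two summands of $N/(\one\otimes\one)=K^2\oplus K^2$, so $\hat H(N)=\hat H(\one\otimes\one)=\one$. The space $\hat H(K^2\otimes K^2)$ is two-dimensional and consists of the classes of the vectors $w\otimes w$. So the connecting homomorphism to $\hat H(N)$ kills $w\otimes w$ for some $w\neq0$. Let $E$ be the pullback along $w$. By naturality, the corresponding connecting homomorphism for $E$ is zero. Thus $\hat H(E\otimes E)$ has length two, which means that $\Lambda$ has length one. This proves the claim.

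Let $\ell_m$ be the length of $\Sym^mE$. The right exact sequence
\[
\Lambda\otimes\Sym^{m-2}E\to E\otimes\Sym^{m-1}E\to\Sym^mE\to0
\]
gives $\ell_m\geq2\ell_{m-1}-\ell_{m-2}$, hence $\ell_m\geq m+1$. Let $W$ be the subobject $\one$ of $E$. The subobjects $W^i\cdot\Sym^{m-i}E$ filter $\Sym^mE$ with sections of length at most one. As $\ell_m$ is unbounded, $W$ is not nilpotent in $\Sym E$. By (N), there is a morphism $E\to\one$ that is non-zero on $W$. So $E$ splits, a contradiction.
\end{proof}

We now recall some facts about the fundamental group from \cite[$\S$8]{De}. The coend $H:=\int^{M\in\cD}M^*\otimes M$ is a commutative Hopf algebra in $\Ind\cD$. Its points $H\to K'$ correspond to the natural tensor automorphisms $z=(z_M)$ of the identity functor, with $z_M\in K'\otimes_K\End(M)$. The functor $\otimes:\cD\boxtimes\cD\to\cD$ is exact and faithful, and it induces a monoidal equivalence between $\cD\boxtimes\cD$ and the category of $H$-comodules in $\cD$.

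Write $\cD$ as the category of finite-dimensional comodules over a coalgebra $C$. Then $H$ is the image under $\otimes$ of the bicomodule $C=\int^MM^*\boxtimes M$. A tensor subcategory $\cD_1$ of $\cD$ corresponds to a subcoalgebra of $C$, so its coend $H_1$ is a Hopf subalgebra of $H$. If $H_1$ has finite length, this subcoalgebra is finite-dimensional, that is, $\cD_1$ is finite.

\begin{theorem}\label{finite}
The tensor category $\cD$ is finite.
\end{theorem}

\begin{proof}
The algebra $H$ is generated by the sum $W$ of the images of $M^*\otimes M$ for $M=X$ and $M=X^*$. A tensor automorphism $z$ acts on $M^*\otimes M$ as $(z_M^{-1})^*\otimes z_M$. By the defining property of the coend, it therefore acts trivially on $W$.

Let $\cD_1$ be the tensor subcategory generated by $W$. Every $z$ acts trivially on $\cD_1$, so every point of $H$ restricts to the counit on $H_1$. The algebra $H_1$ is generated by a subobject of finite length of its augmentation ideal, and this subobject is nilpotent by (N). Hence, $H_1$ has finite length and $\cD_1$ is finite. Note also that $H$ belongs to $\Ind\cD_1$.

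Let $N\subseteq H$ be the intersection of the kernels of all points. Then $H/N$ is a direct sum of copies of $\one$, so it is an ordinary finitely generated reduced $K$-algebra. Since $H/N\otimes H/N$ is also reduced, the Hopf structure descends, and $H/N$ is the coordinate algebra of a smooth affine algebraic group $G$. This group is commutative, as natural automorphisms of the identity functor commute.

Suppose that $\dim G>0$. Then there is a surjective homomorphism $x$ from $G$ to $\mathbb G_m$ or $\mathbb G_a$. View $x$ as an element of $H/N$, and choose $M\subseteq H$ of finite length mapping onto $Kx\cong\one$. By Theorem~\ref{quoted}(4) for $\cD_1$, the map $\Sym^mM\to\one$ splits for some $m\geq1$. Let $q$ be the largest power of $p$ dividing $m$. The composite
\[
\Sym^mM\to\Sym^qM\otimes\Sym^{m-q}M\to\Sym^qM\to\one
\]
is $\binom mq$ times the natural map, and $\binom mq\neq0$ in $K$ by Lucas' theorem. So $\Sym^qM\to\one$ splits too, and $x^q$ lifts to some $y\in\Hom(\one,H)$.

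Let $\delta$ be the comultiplication of $H$. In the multiplicative case, the element $\delta(y)-y\otimes y$ of the commutative ring $\Hom(\one,H\otimes H)$ is killed by all points. In the additive case, the same is true of $\delta(y)-y\otimes1-1\otimes y$. By (N), the element in question is nilpotent. So, after replacing $y$ by $y^{p^i}$ for large $i$, we may assume that $y$ is group-like or primitive, respectively. It is transcendental over $K$ because $x$ is.

If $y$ is group-like, it defines an invertible $H$-comodule of infinite order. So $\cD\boxtimes\cD$, hence $\cD$, has an invertible object of infinite order. If $y$ is primitive, then $y,y^p,y^{p^2},\dots$ are linearly independent primitive elements. They define linearly independent self-extensions of the trivial comodule, so
\[
\Ext^1_{\cD\boxtimes\cD}(\one,\one)=\Ext^1_\cD(\one,\one)\oplus\Ext^1_\cD(\one,\one)
\]
is infinite-dimensional. Both cases contradict Lemma~\ref{small}.

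Thus $H/N$ is finite-dimensional. Choose $M\subseteq H$ of finite length that contains $W$ and the unit, with $M+N=H$. Then $M^2\subseteq M+N_0$ where $N_0:=N\cap M^2$. It follows that $H=\sum_{i\geq0}MN_0^i$. As $N_0$ is nilpotent by (N), $H$ has finite length, and $\cD$ is finite.
\end{proof}

\begin{proof}[Proof of the Embedding Theorem]
The conditions are necessary, since $\Ver_{p^\infty}(K)$ is integral and its objects have finite rank. Conversely, let $\cS$ be an integral PROP with $\rk X<\infty$. Construct $\cA$ as in Proposition~\ref{duals}. Its objects have finite rank by Lemma~\ref{ranks}, so we can form $\cD_0:=\Frac(\cA)$. Lemma~\ref{maximal}, Theorem~\ref{finite} and Theorem~\ref{quoted}(1) give faithful symmetric monoidal functors
\[
\cS\to\cA\to\cD_0\to\cD\to\Ver_{p^n}(K).
\]

For uniqueness, take faithful symmetric monoidal functors from $\cS$ to $\Ver_{p^\infty}(K)$ and to $\Ver_{p^\infty}(K')$. By Propositions~\ref{duals} and~\ref{fractions}, they extend to tensor functors on $\cD_0$. In particular, the ground field $K_0$ of $\cD_0$ embeds in $K$ and in $K'$. Choose an algebraically closed field $\Omega$ containing $K$ and $K'$ compatibly with these embeddings. If $K=K'=\kk$, then $K_0=\kk$ and we take $\Omega=\kk$.

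Let $\cA'$ be the category obtained from $\cD_0$ by applying $\Omega\otimes_{K_0}-$ to its $\Hom$-spaces. We obtain two $\Omega$-linear symmetric monoidal functors $\cA'\to\Ver_{p^\infty}(\Omega)$, both faithful by (\ref{homs}). So $\cA'$ is integral, and the two functors extend to $\Frac(\cA')$. The ground field of $\Frac(\cA')$ contains $\Omega$ and embeds in $\Omega$ over $\Omega$, so it equals $\Omega$. By Theorem~\ref{quoted}(3), the two extensions are isomorphic. Now restrict the isomorphism to $\cS$.
\end{proof}

\section{Identification of the prime T-ideals}\label{ident}

It remains to translate the Embedding Theorem into the language of polynomial identities. In an expression such as $fzg$, the multilinear polynomials $f$ and $g$ are always written in disjoint sets of variables, and $z$ is a new variable.

\begin{lemma}\label{prime}
Let $I$ be the multilinear part of a T-ideal. Then $I$ is the multilinear part of a verbally prime T-ideal if and only if
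\begin{equation}\label{primecond}
x_1\notin I,\qquad\text{and}\qquad f,g\notin I\ \Longrightarrow\ fzg\notin I\quad\text{for all multilinear }f,g.
\end{equation}
\end{lemma}

\begin{proof}
The product of the three T-ideals generated by $f$, $z$ and $g$ lies in the T-ideal generated by $fzg$. This shows that (\ref{primecond}) is necessary. Conversely, assume (\ref{primecond}) and choose a T-ideal $T$ that is maximal subject to having multilinear part $I$. Two strictly larger T-ideals contain multilinear polynomials $f,g\notin I$, so their product contains $fzg\notin T$. Hence $T$ is verbally prime.
\end{proof}

\begin{remark}\label{envelope}
For any algebra $A\in\Ver_{p^n}(K)$, the set $\Id(A)$ is the multilinear part of a T-ideal. Indeed, let $P$ be a projective generator, and put
\[
S:=\Sym(P^*\oplus P^*\oplus\cdots),\qquad E(A):=\Hom(\one,A\otimes S).
\]
Then $E(A)$ is an ordinary associative algebra, and it satisfies $\Id(A)$ because $S$ is commutative. Conversely, fix a surjection $\pi:P^{\oplus j}\to A$. Using disjoint sets of $j$ copies of $P^*$, it defines elements $e_1,e_2,\dots\in E(A)$. For multilinear $f$ of degree $m$, the element $f(e_1,\dots,e_m)$ corresponds to $f_A\circ\pi^{\otimes m}$. So the multilinear identities of $E(A)$ are exactly $\Id(A)$. If we use super vector spaces in place of $\Ver_{p^n}(K)$, then $E(A)$ becomes the Grassmann envelope of $A$ tensored with a polynomial ring.
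\end{remark}

\begin{lemma}\label{azumaya}
Let $A$ be a simple algebra in $\cV:=\Ver_{p^n}(K)$. For each $m\geq1$, the polynomial $x_1y_1x_2\cdots y_{m-1}x_m$ induces an isomorphism
\[
A^{\otimes m}\to A\otimes(A^*)^{\otimes(m-1)},
\]
where the factors on the left correspond to the $x$'s and the dual factors to the $y$'s.
\end{lemma}

\begin{proof}
By iteration, it suffices to treat $m=2$, that is, the natural algebra homomorphism $A\otimes A^{\mathrm{op}}\to A\otimes A^*$.

First we show that the center $Z$ of $A$ is $\one$. A nilpotent subobject of $Z$ generates a nilpotent ideal of $A$, so it is zero. By Theorem~\ref{quoted}(2), the socle of $Z$ is therefore a sum of copies of $\one$. The ring $\Hom(\one,Z)$ is finite-dimensional, commutative and reduced, and it has no non-trivial idempotent because $A$ is simple. So it equals $K$, and the socle of $Z$ is the image of the unit. The unit is not nilpotent, so it splits by Theorem~\ref{quoted}(2) again. Thus $Z=\one$.

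Let $B\subseteq A\otimes A^*$ be the image of $A\otimes A^{\mathrm{op}}$. Then $A$ is a faithful simple $B$-module, so $B$ has no non-zero nilpotent ideal and no non-trivial central idempotent. By Theorem~\ref{quoted}(5), the $B$-modules form an indecomposable exact module category over $\cV$. The internal endomorphism algebra of $A$ in this module category is $Z=\one$. By \cite[Theorem 7.10.1]{EGNO}, the functor $M\mapsto A\otimes M$ is an equivalence from $\cV$ to $B$-modules. In particular, $B\cong A\otimes M$ for some $M$. Taking internal homomorphisms into $A$ gives $A\cong M^*$. So $\FPdim B=(\FPdim A)^2$. Since $B$ is a quotient of $A\otimes A^{\mathrm{op}}$ and a subobject of $A\otimes A^*$, it is equal to both.
\end{proof}

Let $\Ass$ be the PROP generated by an associative multiplication $X\otimes X\to X$ without unit. Its morphisms $X^{\otimes m}\to X$ are the multilinear polynomials in $x_1,\dots,x_m$. Symmetric monoidal functors out of $\Ass$ are the same as non-unital algebras in the target. Let $I$ be the multilinear part of a T-ideal. Define $\cJ_I$ to be the collection of morphisms $\phi:X^{\otimes n}\to X^{\otimes m}$ such that
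\begin{equation}\label{ideal}
g\circ(\phi\otimes1_{X^{\otimes l}})\in I\qquad\text{for all }l\geq0\text{ and all }g:X^{\otimes(m+l)}\to X.
\end{equation}
As $I$ is stable under substitution of monomials, $\cJ_I$ is a tensor ideal. As $I$ is stable under multiplication by new variables, the morphisms in $\cJ_I$ with target $X$ are exactly the elements of $I$.

\begin{lemma}\label{prop}
If $I\neq0$ satisfies (\ref{primecond}), then $\Ass/\cJ_I$ is integral and $X$ has finite rank in it.
\end{lemma}

\begin{proof}
We have $\operatorname{id}_\one\notin\cJ_I$ since $x_1\notin I$. Suppose that $\phi,\phi'\notin\cJ_I$, so that there are polynomials $f=g\circ(\phi\otimes1)$ and $f'=g'\circ(\phi'\otimes1)$ not in $I$. Up to renaming the variables, $fzf'$ has the form $g''\circ(\phi\otimes\phi'\otimes1)$. Since $fzf'\notin I$, we get that $\phi\otimes\phi'\notin\cJ_I$.

By a theorem of Kemer \cite{K2}, an algebra in characteristic $p$ with a non-zero identity satisfies all multilinear identities of the matrix algebra $M_N(\kk)$ for some $N$. For $m>N^2$, the polynomials $g\circ(a_m(X)\otimes1)$ are alternating in $m$ variables, so they vanish on $M_N(\kk)$. Hence $a_m(X)\in\cJ_I$.
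\end{proof}

\begin{proof}[Proof of the Main Theorem]
Let $A$ be a simple algebra in $\Ver_{p^\infty}(K)$. Then $\Id(A)\neq0$ because $A$ has finite rank. If $f_A$ and $g_A$ have non-zero images $M$ and $M'$, then $A(MAM')A=(AMA)(AM'A)=A$. So $MAM'\neq0$, which means that $fzg\notin\Id(A)$. By Remark~\ref{envelope} and Lemma~\ref{prime}, $\Id(A)$ is the multilinear part of a non-zero verbally prime T-ideal.

Conversely, let $I$ be the multilinear part of a non-zero verbally prime T-ideal. It is non-zero by linearization, and it satisfies (\ref{primecond}). By Lemma~\ref{prop} and the Embedding Theorem, there is a faithful symmetric monoidal functor $\Ass/\cJ_I\to\Ver_{p^\infty}(K)$. The image of $X$ is a non-unital algebra $A_0$, lying in some $\Ver_{p^n}(K)$, with $\Id(A_0)=I$.

Let $J$ be the largest nilpotent ideal of $A_0$. If $f\in\Id(A_0/J)$, then $fz_1fz_2\cdots f\in I$ when there are enough factors, so $f\in I$ by (\ref{primecond}). Thus $\Id(A_0/J)=I$. The unital algebra $\one\oplus A_0/J$ has no non-zero nilpotent ideal. By Theorem~\ref{quoted}(5), it is a product of simple algebras, so its ideal $A_0/J$ is a product $A_1\times\cdots\times A_r$ of simple algebras too. Hence $I=\bigcap_i\Id(A_i)$. If there were $f_i\in\Id(A_i)\setminus I$ for every $i$, then $f_1z_1f_2\cdots z_{r-1}f_r\in I$ would contradict (\ref{primecond}). So $I=\Id(A_i)$ for some $i$.

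For the last assertions, let $A$ be simple and $I=\Id(A)$. We claim that the functor $\Ass\to\Ver_{p^\infty}(K)$ defined by $A$ has kernel $\cJ_I$. The kernel is contained in $\cJ_I$ by (\ref{ideal}). If $\phi:X^{\otimes n}\to X^{\otimes m}$ has non-zero image and $m\geq1$, then Lemma~\ref{azumaya} shows that (\ref{ideal}) fails for $g=x_1y_1x_2\cdots y_{m-1}x_m$. The only non-zero morphisms with $m=0$ are the non-zero multiples of $\operatorname{id}_\one$, and these are not in $\cJ_I$. This proves the claim.

So two simple algebras with the same identities define two faithful functors on the same PROP $\Ass/\cJ_I$. By the uniqueness part of the Embedding Theorem, the algebras are isomorphic over a common extension, and over $\kk$ if $K=K'=\kk$. The converse holds because extension of scalars is faithful, so does not change $\Id(A)$.
\end{proof}

Finally, we justify the Example in the introduction, where $\kk$ is algebraically closed. The algebra $X\otimes X^*$ is Morita equivalent to $\one$, so it is simple, and its modules are the objects $X\otimes M$. If $X\otimes X^*$ and $X'\otimes X'^*$ have the same identities, they are isomorphic by the Main Theorem. Then $X'\cong X\otimes M$ with $\FPdim M=1$, so $M$ is invertible.

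To prove (\ref{exponent}), let $A:=L_n\otimes L_n^*$, and let $b_m$ be the dimension of the image of $\kk S_m$ in $\End(L_n^{\otimes m})$. The functor from the oriented Brauer category to $\TILT{GL_n}$ is full \cite[$\S$3]{BEEO}, so $b_m=\dim\End(V_n^{\otimes m})$ in $\TILT{GL_n}$. That category is semisimple with finitely many simple objects up to determinant twists. Hence, $b_m^{1/m}$ tends to $(\FPdim L_n)^2$, which is the right hand side of (\ref{exponent}). Monomials of degree $m$ act on $A$ as $(m+1)$-cycles, so $c_m\leq b_{m+1}$.

For the lower bound, let $d=\rk A$, and let $c$ be obtained from $x_1y_1x_2\cdots y_{d-1}x_d$ by alternating the $x$'s. Then $c_A\neq0$ by Lemma~\ref{azumaya}. Let $w$ be a word in new variables. By (\ref{trace}), substituting $wx_i$ for $x_i$ and summing over $i$ multiplies $c_A$ by the trace of left multiplication by $w$ on $A$. This trace is $n\operatorname{tr}(w)$, and $n\neq0$ in $\kk$. The new polynomial is still alternating in the $x$'s, so the operation can be repeated. It follows that $\tau\otimes c_A$ is given by a multilinear polynomial of degree $m+2d-1$ whenever $\tau:A^{\otimes m}\to\one$ is a multilinear product of traces. These products span a space of dimension $b_m$, and $\tau\mapsto\tau\otimes c_A$ is injective. Thus $c_{m+2d-1}\geq b_m$, which proves (\ref{exponent}). For $2\leq n\leq p-2$ the limit is a cyclotomic unit greater than one, hence, it is irrational.

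\end{document}
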